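\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
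\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Finiteness for isopolar hyperbolic surfaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
The eigenvalues and scattering poles of a hyperbolic surface of finite area together determine it up to finitely many possibilities, by a theorem of M\"uller. We show that, within each topological type, the scattering poles alone suffice. The number of cusps is arbitrary and no genericity is assumed.
\end{abstract}

\section{Introduction}
McKean \cite{McK} proved in 1972 that only finitely many closed hyperbolic surfaces can share a Laplace spectrum. On a surface of finite area with $n\geqslant1$ cusps there is also continuous spectrum. It is described by an $n\times n$ scattering matrix $\Phi(s)$, and the poles of
$$
\varphi(s):=\det\Phi(s)
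$$
are the \emph{scattering poles}. M\"uller \cite{Mu} extended McKean's theorem to these surfaces, taking as data the scattering poles \emph{and} the $L^2$-eigenvalues. Borthwick, Judge and Perry \cite{BJP} did the same for the resonances of geometrically finite surfaces of infinite area. In all three cases the data determine the lengths of the closed geodesics.

This leaves open whether the eigenvalues are needed in M\"uller's theorem. The question is a natural one because, by the work of Phillips and Sarnak \cite{PS}, embedded eigenvalues are expected to be exceptional. When they are present, however, they can dominate the trace formula, which then no longer recovers the closed geodesics from the poles. Uniqueness cannot be expected, as the examples of B\'erard \cite{Be} and Zelditch \cite{Ze} show. Isozaki, Kurylev and Lassas \cite{IKL} do obtain uniqueness, but from an infinite generalized scattering matrix built from exponentially growing eigenfunctions. We prove in Theorem \ref{main} that the poles of the single function $\varphi$ determine a surface of given type up to finitely many possibilities.

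Up to a common factor, the entries of $\Phi$ are sums of $e^{-s\ell}$ over the lengths $\ell$ of arcs joining two cusps. For surfaces with geodesic boundary, Masai and McShane \cite{MM} showed that the analogous set of lengths gives finiteness. The difficulty in our problem is that a determinant has signs, so that it is not clear which lengths survive in $\varphi$. We do not attempt to identify them. Instead we show in \S\ref{path} that if $\varphi$ is constant along a path, then so are the determinants of many twisted scattering matrices. In \S\ref{thin} we prove an algebraic independence statement for the entries of these matrices, by adapting the Kolchin--Ostrowski theorem on primitives \cite{Os,Ko}. In \S\ref{rigid} this is shown to contradict their unitarity. Degenerating sequences are excluded by a separate argument in \S\ref{degen}, and the two results are combined in \S\ref{finite}.

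\section{Statement of main results}

\subsection{Preliminaries}
Let $X=\G\backslash\HH$ be a complete, connected, oriented hyperbolic surface of finite area. Its \emph{type} is $(g,n)$, where $g$ is the genus and $n\geqslant1$ the number of cusps. The group $\G$ is free and we lift it to $\SL(2,\R)$. For the $i$th cusp choose a generator $P_i$ of its stabilizer $\G_i$ and a matrix $\sigma_i\in\SL(2,\R)$ with
\begin{equation}\label{scal}
\sigma_i^{-1}P_i\sigma_i=\pm u,\qquad u:=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\end{equation}
Let $\cC_{ij}$ be the set $\G_i\backslash\G/\G_j$, with the trivial double coset removed when $i=j$. For $\alpha=\G_i\g\G_j\in\cC_{ij}$, let $c(\alpha)$ be the lower left entry of $\sigma_i^{-1}\g\sigma_j$. It is defined up to sign, and $2\log|c(\alpha)|\geqslant0$ is the length of the corresponding geodesic arc between horocycles of length $1$.

\begin{defin}
For $\Re s>1$ the \emph{scattering matrix} of $X$ has entries
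\begin{equation}\label{Phi}
\Phi_{ij}(s):=\kappa(s)\sum_{\alpha\in\cC_{ij}}|c(\alpha)|^{-2s},\qquad
\kappa(s):=\sqrt\pi\,\frac{\G(s-1/2)}{\G(s)}.
\end{equation}
Its determinant is written $\varphi_X(s)$.
\end{defin}

The following facts are due to Selberg; see \cite{Se,Iw,Mu}. The Eisenstein series $E_j(z,s)$ has constant term $\delta_{ij}y^s+\Phi_{ij}(s)y^{1-s}$ at the $i$th cusp. The series in \eqref{Phi} converge for $\Re s>1$ and diverge at $s=1$. The matrix $\Phi$ is symmetric, continues meromorphically to $\C$, and satisfies
\begin{equation}\label{fe}
\Phi(s)\Phi(1-s)=I.
\end{equation}
It is therefore unitary on the line $\Re s=1/2$. Finally, $\varphi_X$ has finite order.

\subsection{Isopolar surfaces}

\begin{defin}
Two surfaces $X$, $Y$ are \emph{isopolar} if the poles of $\varphi_X$ and $\varphi_Y$, counted with multiplicity, agree with at most finitely many exceptions.
\end{defin}

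\begin{theorem}\label{main}
For every type $(g,n)$ with $n\geqslant1$, a set of mutually isopolar hyperbolic surfaces of type $(g,n)$ contains only finitely many isometry classes.
\end{theorem}

The genus must be restricted. If $X'\to X$ is a covering of degree $d$ that is totally ramified at every cusp, then the Eisenstein series of $X'$ are $d^{-s}E_j$. Hence its scattering matrix is $d^{1-2s}\Phi(s)$, and $X'$ is isopolar to $X$. When $n\geqslant2$, for example, there are cyclic coverings of this kind for all odd primes $d$.

We deduce Theorem \ref{main} from the next two results.

\begin{theorem}\label{thrigid}
A real-analytic path $\tau\mapsto X_\tau$ in Teichm\"uller space along which $\varphi_{X_\tau}$ does not change is constant.
\end{theorem}

\begin{theorem}\label{thcompact}
A set of mutually isopolar surfaces of type $(g,n)$ is relatively compact in moduli space.
\end{theorem}

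\section{Background results and notation}\label{back}

We begin by passing from the poles to the function.

\begin{lemma}\label{nu}
Let $X$, $Y$ be isopolar, each with $n$ cusps. Let $a_X,a_Y\in\Z\setminus\{0\}$ be the leading coefficients of the Dirichlet series $\kappa^{-n}\varphi_X$, $\kappa^{-n}\varphi_Y$. Then
$$
\varphi_X(s)=\pm\nu^{1-2s}\varphi_Y(s)\qquad\text{for}\qquad \nu=|a_X/a_Y|.
$$
\end{lemma}
\begin{proof}
By \eqref{fe}, $f=\varphi_X/\varphi_Y$ has finitely many zeros and poles. It has finite order, so $f'/f$ is rational. As $\Re s\to\infty$ we have $f(s)=AB^s(1+O(e^{-\varepsilon\Re s}))$, where $A=a_X/a_Y$ and $B,\varepsilon>0$. Thus the rational function $f'/f-\log B$ decays exponentially and is zero. Hence $f=AB^s$, and $f(s)f(1-s)=1$ gives $B=A^{-2}$.
\end{proof}

We use the usual description of Teichm\"uller space $\cT$ by representations $\rho:\G\to\SL(2,\R)$ of a fixed group. Choose $\g_0\notin\G_1$ and normalize the tuple $(\rho,\sigma_1,\dots,\sigma_n)$ by
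$$
\sigma_1=I,\qquad \rho(\g_0)\infty=0,\qquad \sigma_i^{-1}\infty=0\quad(i>1),
$$
choosing signs continuously. This identifies $\cT$ with an open subset of the real algebraic set defined by these conditions and \eqref{scal}. Each $c(\alpha)$ is a polynomial function on it. We omit $\rho$ from the notation. Nearby surfaces are related by nearly isometric maps preserving the horocycles of length $1$. So each $X_*\in\cT$ has a neighborhood on which
\begin{equation}\label{lip}
|c(\alpha)(X)|\geqslant|c(\alpha)(X_*)|^{1/2}\qquad\text{for all }\alpha.
\end{equation}

Two further results will be needed. The first is the functional equation with a twist \cite{Se,Ve}. Let $\pi$ be a finite-dimensional real orthogonal representation of $\G$ in which the fixed space of each $P_i$ is a line, spanned by a unit vector $\xi_i$. Then the matrix with entries
\begin{equation}\label{twist}
\kappa(s)\sum_{\alpha=\G_i\g\G_j\in\cC_{ij}}\langle\pi(\g)\xi_j,\xi_i\rangle\,|c(\alpha)|^{-2s}
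\end{equation}
continues meromorphically to $\C$ and satisfies \eqref{fe}.

The second is the amenability criterion that originates with Brooks \cite{Br}. We use \cite[Theorem 1.1]{CDST}, whose hypothesis of strong positive recurrence holds for cofinite Fuchsian groups. It gives, for any subgroup $H$ of $\G$:
\begin{equation}\label{amen}
\G/H\text{ has no $\G$-invariant mean}\quad\Longrightarrow\quad
\sum_{h\in H}\|h\|^{-2\sigma}<\infty\ \text{ for some }\sigma<1.
\end{equation}

\section{Scattering matrices along a path}\label{path}
Throughout \S\S\ref{path}--\ref{rigid} we suppose that Theorem \ref{thrigid} is false. So $\tau\mapsto X_\tau$ is a non-constant real-analytic map from an open interval to $\cT$, and $\varphi_{X_\tau}=\varphi$ for all $\tau$.

\subsection{Formal series}
The entries of the matrices $\g\in\G$ and $\sigma_i$ are now analytic functions of $\tau$. Let $K$ be the field they generate over $\Q$, and let $k$ be the subfield of constant functions. Both fields are finitely generated, and $k$ is algebraically closed in $K$. Put
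$$
\Lambda:=K^\times/\{\pm1\},\qquad\Lambda_0:=k^\times/\{\pm1\}.
$$
Call $\tau$ \emph{generic} if all elements of $K^\times$ are finite and non-zero at $\tau$. This excludes countably many points. Fix a generic $\tau_0$ and write $|g|:=|g(\tau_0)|$. The map $|\cdot|$ embeds $\Lambda$ in $\R_{>0}$.

Let $\cF$ be the set of formal sums $f=\sum_{g\in\Lambda}a_g[g]$, with $a_g\in\C$, having only finitely many non-zero terms with $|g|$ below any bound. With $[g][h]=[gh]$ it is a field, and the series supported on a subgroup of $\Lambda$ form a subfield. When it converges absolutely we write
$$
f(s):=\sum a_g|g|^{-2s};
$$
this function determines $f$. Let $\cE\subset\cF$ be the field of fractions of the series that converge absolutely for $\Re s>1$. Let $\cM$ and $\cM_+$ be the fields of meromorphic functions on $\C$ and on $\Re s>1$. Then $\cE$ and $\cM$ are both subfields of $\cM_+$.

Let $M$ be the symmetric matrix with entries $\sum_{\alpha\in\cC_{ij}}[c(\alpha)]$. Substituting $|g(\tau)|^{-2s}$ for $[g]$ gives a matrix $M(\tau)$, and $\kappa M(\tau)$ is the scattering matrix of $X_\tau$. If $[g]$ occurs in $\det M$, then for every generic $\tau$ the term $|g(\tau)|^{-2s}$ occurs in the fixed series $\kappa^{-n}\varphi$. A non-constant function in $K$ takes values in a given countable set at only countably many points. Therefore
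\begin{equation}\label{detM}
\det M\ \text{ is supported on }\ \Lambda_0 .
\end{equation}

\subsection{The coefficient ring}
If every point of the orbit $\G\infty$ were independent of $\tau$, the path would be constant. So there is $\g_1\in\G$ with $\g_1\infty$ non-constant. For $i=0,1$ let $(c_i,d_i)$ be the lower row of $\g_i^{-1}$. Since $\g_i\infty=-d_i/c_i$,
\begin{equation}\label{nonconst}
d_0/c_0-d_1/c_1\notin k.
\end{equation}
The lower left entry of $\g_1^{-1}\g_0$ is $c_0c_1(d_0/c_0-d_1/c_1)$. Hence one of $\g_0^{-1}$, $\g_1^{-1}$, $\g_1^{-1}\g_0$ has a non-constant lower left entry. Call this element $\g_2$ and this entry $\theta$.

Choose a finitely generated subring $R$ of $K$ containing the entries of all $\g$ and $\sigma_i$ and a set of generators of the field $k$. We require that $2,c_0,c_1,\theta$ be units of $R$, and also that one element $b_1$ in the support of $\det M$ be a unit. After inverting one more element we may assume, by generic smoothness, that $R$ is smooth over $\Z[\theta]$. In particular $R$ is regular.

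A prime $\fq\subset R$ of height one is \emph{horizontal} if $\fq\cap k=0$. These primes are the prime divisors of the normal affine $k$-variety $\operatorname{Spec}(kR)$. Let $\Lambda_1\supset\Lambda_0$ be the group of $g\in\Lambda$ with valuation zero at every horizontal prime.

\subsection{Twisting by Steinberg representations}
Set
$$
N:=n(n+1)/2,\qquad r:=N^2+1.
$$
The ring $R$ has a homomorphism to a number field, and so has homomorphisms to $\F_p$ for infinitely many primes $p$. Fix such maps $R\to\F_{p_j}$, with kernels $\fp_j$, for distinct primes $p_1,\dots,p_r>r$. The \emph{pattern} of $g\in R$ is the set $A(g):=\{j:g\in\fp_j\}$. For $A\subset\{1,\dots,r\}$ put
$$
w_j(A):=\begin{cases}1&\text{if }j\in A,\\-1/p_j&\text{if }j\notin A.\end{cases}
$$
Let $M_j$ be obtained from $M$ by multiplying each term $[c]$ by $w_j(A(c))$.

\begin{prop}\label{stein}
For each $j$ and $\tau$, the matrix $\kappa M_j(\tau)$ is meromorphic on $\C$ and satisfies \eqref{fe}. Its determinant does not depend on $\tau$.
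\end{prop}
\begin{proof}
Write $p=p_j$. Reduction modulo $\fp_j$ gives an action of $\G$ on $\PP^1(\F_p)$. Let $\pi$ be the representation on real functions with sum zero. By \eqref{scal}, $P_i$ fixes $x_i=\sigma_i\infty$ and permutes the other $p$ points cyclically. Its fixed space in $\pi$ is spanned by the unit vector $\xi_i=(1+1/p)^{1/2}(\delta_{x_i}-1/(p+1))$. Now $\langle\pi(\g)\xi_{i'},\xi_i\rangle$ equals $1$ if $\g x_{i'}=x_i$, that is if $c(\G_i\g\G_{i'})\in\fp_j$, and equals $-1/p$ otherwise. Thus $\Psi:=\kappa M_j(\tau)$ is the matrix \eqref{twist} for $X_\tau$, and the first statement follows.

On series supported on $R$, deleting the terms $[g]$ with $g\in\fp_j$ is a ring homomorphism. It sends $M$ to $(1+1/p)^{-1}(M-M_j)$. By \eqref{detM}, $\det(M-M_j)$ is supported on $\Lambda_0$, and it is non-zero because $b_1\notin\fp_j$. Hence, with $\Phi=\kappa M(\tau)$, the function $h=\det(\Phi-\Psi)$ is non-zero and independent of $\tau$. The two functional equations give
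$$
h(1-s)=\det\bigl(\Phi(s)^{-1}-\Psi(s)^{-1}\bigr)=\frac{(-1)^nh(s)}{\varphi(s)\det\Psi(s)},
$$
which expresses $\det\Psi$ in terms of $h$ and $\varphi$.
\end{proof}

Let $F_A$ be the symmetric matrix formed by those terms $[c]$ of $M$ with $c\notin\Lambda_1$ and $A(c)=A$. Then
\begin{equation}\label{split}
M_j=M_j^0+M_j^+,\qquad M_j^+:=\sum_Aw_j(A)F_A,
\end{equation}
where $M_j^0$ is supported on $\Lambda_1$.

\section{Thin series}\label{thin}

\begin{defin}
A series in $\cF$ is \emph{thin} if it is supported on $R$ and converges absolutely at some real $s<1$. The thin series form a ring, whose field of fractions is denoted by $\cK\subset\cE$.
\end{defin}

Any subseries of a thin series is thin.

\subsection{Convergence and divergence}

\begin{lemma}\label{conv}
Let $\fq$ be any prime of $R$ of height one. Then $\sum_{\alpha\in\cC_{ij},\,c(\alpha)\in\fq}[c(\alpha)]$ is thin.
\end{lemma}
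\begin{proof}
Let $L$ be the field of fractions of $R/\fq$ and let $\overline\G$ be the image of $\G$ in $\PSL(2,L)$. After conjugation by a translation, its elements $u$ and $\g_2u\g_2^{-1}$ become
$$
\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-\theta^2&1\end{pmatrix}.
$$
If $L$ has characteristic $0$, embed it in $\C$. Since $\theta\neq0$ in $L$, large powers of these two elements generate a free group of rank two. If $L$ has characteristic $p$, then $p\geqslant3$. By flatness $\fq\cap\Z[\theta]$ has height at most one, so it equals $(p)$ and $\theta$ is transcendental over $\F_p$. Give $\F_p(\theta)$ an absolute value with $|\theta|>1$. Ping-pong with the subsets $|x|<1$ and $|x|\geqslant1$ of the projective line shows that the two elements generate $\Z/p*\Z/p$. In both cases $\overline\G$ is not amenable.

Let $H\subset\G$ be the stabilizer of $x_i=\sigma_i\infty\in\PP^1(L)$. It contains the kernel of $\G\to\overline\G$ and has solvable image. An invariant mean on $\G/H$ would therefore make $\overline\G$ amenable. So \eqref{amen} applies to $H$, on the surface $X_{\tau_0}$.

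The condition $c(\G_i\g\G_j)\in\fq$ means that $\g x_j=x_i$, and such $\g$ lie in a single coset $H\g'$. Every double coset has a representative for which the diagonal entries of $\sigma_i^{-1}\g\sigma_j$ are at most $|c|$ in absolute value. As $|c|\geqslant1$, this representative has $\|\g\|\ll|c|$. Our series at $s=\sigma$ is thus $\ll\sum_{h\in H}\|h\|^{-2\sigma}$.
\end{proof}

\begin{lemma}\label{diverge}
For every $A$, the $(1,1)$ entry of $F_A$ diverges at $s=1$.
\end{lemma}
\begin{proof}
Let $b$ be the number of prime divisors at infinity in a normal projective closure of $\operatorname{Spec}(kR)$. If $y\in K\setminus k$ and $m\in\Z$, then $y+m$ vanishes on some prime divisor of this closure, and different $m$ give different divisors. So for all but at most $b$ integers $m$, the function $y+m$ has positive valuation at a horizontal prime.

Identify $\cC_{11}$ with the set of finite points $x=\g\infty$ modulo $\Z$. If $\g$ has first column $(a,c)^t$, then $x=a/c$ and we write $c(x)=c$. Let $i\in\{0,1\}$ and $m\in\Z$. The point $x'=\g_i^{-1}(x+m)$ satisfies
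\begin{equation}\label{move}
c(x')=c_i(a+mc)+d_ic=c_ic\,(y+m),\qquad x'=\g_i^{-1}\infty-\frac1{c_i^2(y+m)},
\end{equation}
where $y=x+d_i/c_i$.

Start with any $x$ such that $0\leqslant x(\tau_0)<1$, and make two such moves. In the first take $i=0$ and choose $m$ modulo $p_1\cdots p_r$ so that $c(x')$ lies in no $\fp_j$. For each $j$ this excludes one residue if $c\notin\fp_j$, and none if $c\in\fp_j$, since then $a\notin\fp_j$. In the second move, from $x'$ to $x''$, use \eqref{nonconst} to choose $i$ with $x'+d_i/c_i\notin k$. Choose $m$ modulo $p_1\cdots p_r$ so that $c(x'')$ has pattern $A$. By avoiding at most $b$ values of $m$ we also have $c(x'')\notin\Lambda_1$.

In each move, $m$ can be taken from a finite range, independent of $x$, on which $|y+m|\geqslant1$. By \eqref{move}, the numbers $x'(\tau_0)$ and $x''(\tau_0)$ are then bounded and $|c(x'')|\ll|c(x)|$. Only finitely many injective maps have been used, so $x\mapsto x''\bmod\Z$ has fibers of bounded size. The lemma now follows from $\sum_x|c(x)|^{-2}=\infty$.
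\end{proof}

\subsection{Algebraic independence}
For $f\in\cF$ and a divisor $\fd$ of $R$, let $f_\fd$ consist of the terms $[g]$ of $f$ with $\operatorname{div}g=\fd$. Let $G$ be the group of unitary characters of the divisor group that are trivial on all but finitely many primes. Each $\chi\in G$ gives an automorphism
$$
f\mapsto f^\chi:=\sum_\fd\chi(\fd)f_\fd
$$
of $\cF$, preserving the ring of thin series. As $R$ is normal, the series fixed by $G$ are those supported on $R^\times$. Let $F$ be an entry of some $F_A$. It has no terms in $R^\times$, and so Lemma \ref{conv} shows that
\begin{equation}\label{prim}
F_\fd\ \text{ and }\ F^\chi-F\ \text{ are thin, for all }\fd\text{ and all }\chi\in G.
\end{equation}

\begin{lemma}\label{notin}
The $(1,1)$ entry $F$ of $F_A$ does not belong to $\cK$.
\end{lemma}
\begin{proof}
Suppose that $fF=h$ with $f,h$ thin and $f\neq0$. Thin series are holomorphic near $s=1$. Let $m$ be the least order of vanishing there of any $f_\fd(s)$. The sum $h_\fd=\sum_\fe f_\fe F_{\fd-\fe}$ is finite, because only effective divisors occur. So by \eqref{prim} every $h_\fd$, and hence every $h^\chi$, vanishes to order at least $m$ at $s=1$.

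The $m$th derivative of $f^\chi$ at $1$ is $\sum_\fd\chi(\fd)f_\fd^{(m)}(1)$. This is a non-zero, absolutely convergent Fourier series on the compact dual of the divisor group. Since $G$ is dense in that dual, it is non-zero for some $\chi\in G$. Then $F^\chi=h^\chi/f^\chi$ stays bounded as $s\to1^+$, and by \eqref{prim} so does $F$. The coefficients of $F$ are non-negative, so this contradicts Lemma \ref{diverge}.
\end{proof}

For each $A$, choose entries of $F_A$ forming a basis $\cB_A$ for the $\cK$-span of all its entries in $\cF/\cK$. By Lemma \ref{notin}, $\cB_A$ is not empty. The first part of the next proof is the Kolchin--Ostrowski argument \cite{Os,Ko}, with the automorphisms $\chi$ in place of derivations.

\begin{prop}\label{indep}
The elements of all the $\cB_A$, taken together, are algebraically independent over $\cK$.
\end{prop}
\begin{proof}
List them as $\mathbf f=(f_1,\dots,f_m)$, and suppose that $P(\mathbf f)=0$ for some non-zero $P\in\cK[y_1,\dots,y_m]$. Choose $P$ with least leading monomial in the degree-lexicographic order, and with leading coefficient $1$. For $\chi\in G$ we have $\mathbf f^\chi=\mathbf f+\mathbf a_\chi$ with $\mathbf a_\chi\in\cK^m$. The polynomial $P^\chi(\mathbf y+\mathbf a_\chi)$ vanishes at $\mathbf f$ and has the same leading term as $P$, so it equals $P$. A suitable partial derivative of $P$ of order $\deg P-1$ is a non-constant polynomial $L=\sum_il_iy_i+l_0$, and it satisfies $L^\chi(\mathbf y+\mathbf a_\chi)=L(\mathbf y)$. It follows that $l_1,\dots,l_m$ and $e:=L(\mathbf f)$ are fixed by $G$. They are therefore supported on $R^\times$.

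Write $l_0=h/f$ with $f,h$ thin, and choose $\fd$ with $f_\fd\neq0$. Then
$$
f_\fd\,e=\sum_{i\geqslant1}l_i\,(ff_i)_\fd+h_\fd .
$$
By \eqref{prim}, $(ff_i)_\fd$ is a finite sum of products of thin series. Hence $e\in\cK$, and so
$$
D:=\sum_{i\geqslant1}l_if_i\in\cK .
$$

The series $D$ is supported on $R$. We claim that, for any such series in $\cK$, the subseries supported outside $\fp_j$ is also in $\cK$. Let $v$ be the order function of the regular local ring $R_{\fp_j}$. It is a valuation which is non-negative on $R$ and positive there exactly on $\fp_j$. Write $fD=h$ for new thin series $f\neq0$ and $h$, and let $t$ be the least value of $v$ on the support of $f$. Comparing terms of valuation $t$ gives $f_{v=t}\,D_{v=0}=h_{v=t}$, which proves the claim.

Applying the claim for $j=1,\dots,r$ in turn, we see that the part of $D$ with any given pattern $A$ is in $\cK$. Multiplication by a unit does not change a pattern, so this part is $\sum_{f_i\in\cB_A}l_if_i$. By the choice of $\cB_A$, all of $l_1,\dots,l_m$ vanish. This is a contradiction.
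\end{proof}

For $1\leqslant a\leqslant r$, let $\partial_a$ be the partial derivative on the polynomial ring $\cK[\mathbf f]$ with respect to one element of $\cB_{\{a\}}$. The entries of $F_A$ are affine combinations of $\cB_A$ over $\cK$. Therefore $\partial_aF_A=0$ for $A\neq\{a\}$, while $B_a:=\partial_aF_{\{a\}}$ is a non-zero symmetric matrix over $\cK$. By \eqref{split},
\begin{equation}\label{Wa}
W^{(a)}:=(\partial_aM_1^+,\dots,\partial_aM_r^+)=\bigl(w_1(\{a\})B_a,\dots,w_r(\{a\})B_a\bigr).
\end{equation}
Since $p_j>r$, the matrix $(w_j(\{a\}))_{j,a}$ is strictly diagonally dominant. Hence $W^{(1)},\dots,W^{(r)}$ are linearly independent over $\cM_+$.

\section{Rigidity}\label{rigid}
Write $\mathbf M=(M_1,\dots,M_r)$, and similarly $\mathbf M^0$, $\mathbf M^+$ and $\mathbf M(\tau)$. We identify $\mathbf M$ with $\mathbf M(\tau_0)$. Let $\mathbf Y=(Y_1,\dots,Y_r)$ be a tuple of symmetric matrices of indeterminates, and put
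$$
J:=\{P\in\cM[\mathbf Y]:P(\mathbf M(\tau))=0\text{ for all }\tau\}.
$$
Let $T$ be the corresponding tangent space. It consists of the tuples $W=(W_1,\dots,W_r)$ of symmetric matrices over $\cM$ with $dP_{\mathbf M}(W)=0$ for all $P\in J$. We shall obtain incompatible bounds for the dimension of
$$
T':=\{W\in T:\Tr(M_i^{-1}W_j)=0\text{ for all }i,j\}.
$$

\begin{prop}\label{lower}
We have $\dim_{\cM}T'\geqslant r$.
\end{prop}
\begin{proof}
The space $T'$ is defined by linear equations, so it is enough to show that the tuples \eqref{Wa} solve them over $\cM_+$. Let $P\in J$ have degree $e$. We first prove that
\begin{equation}\label{tang}
dP_{\mathbf M}(W^{(a)})=0.
\end{equation}

Let $V$ be the vector of all monomials of degree at most $e$ in the entries of $\mathbf M$. Decompose it according to the cosets $C=g_C\Lambda_0$:
$$
V=\sum_C[g_C]\,U_C,\qquad U_C\text{ supported on }\Lambda_0 .
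$$
Then $V(\tau)=\sum_C|g_C(\tau)|^{-2s}U_C(s)$. Choose a basis $V(\tau_1),\dots,V(\tau_h)$ for the $\cM_+$-span of the $V(\tau)$, and let $\Omega$ be its exterior product. The coordinates of all the $\Omega\wedge U_C$ are Dirichlet series $\sum a_\lambda\lambda^{-2s}$, with $\lambda$ in one countable subgroup $\Lambda'$ of $\R_{>0}$. Choose a generic $\tau$ with $|g(\tau)|\notin\Lambda'$ for every non-constant $g\in K$. In the identity
$$
0=\Omega\wedge V(\tau)=\sum_C|g_C(\tau)|^{-2s}\,\Omega\wedge U_C,
$$
different cosets then contribute disjoint sets of frequencies. So every $\Omega\wedge U_C$ vanishes, and $U_C$ lies in the span of the $V(\tau)$.

It follows that the coefficient vector of $P$ annihilates every $U_C$. The solutions of these linear equations have a basis over the field generated by the entries of the $U_C$. In proving \eqref{tang} we may therefore replace $P$ by a polynomial whose coefficients lie in $\cE$ and are supported on $\Lambda_0$, and which satisfies $P(\mathbf M)=0$ in $\cF$.

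Now $Q(\mathbf Y):=P(\mathbf M^0+\mathbf Y)$ vanishes at $\mathbf M^+$ and has coefficients supported on $\Lambda_1$. Let $V^+$ be the vector of monomials of degree at most $e$ in $\mathbf M^+$, and let $V^+_C$ be its part supported on a coset $C$ of $\Lambda_1$. The coefficient vector of $Q$ annihilates each $V_C^+$. A coset of $\Lambda_1$ is determined by the horizontal part of a divisor, and this can be written as a sum of non-zero effective divisors in only finitely many ways. By Lemma \ref{conv}, the entries of $V_C^+$ are thus finite sums of products of thin series. Hence $Q$ is an $\cF$-linear combination of polynomials $Q'\in\cK[\mathbf Y]$ whose coefficient vectors annihilate all the $V_C^+$. Each of these has $Q'(\mathbf M^+)=0$, and applying $\partial_a$ gives $dQ'_{\mathbf M^+}(W^{(a)})=0$. This proves \eqref{tang}.

By Proposition \ref{stein}, $\det Y_i-\det M_i$ belongs to $J$. For this polynomial, \eqref{tang} says that $w_i(\{a\})\Tr(M_i^{-1}B_a)=0$. So $\Tr(M_i^{-1}B_a)=0$ for every $i$. All components of $W^{(a)}$ are multiples of $B_a$, and the remaining equations for $T'$ follow.
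\end{proof}

\begin{prop}\label{upper}
We have $\dim_{\cM}T'\leqslant N^2$.
\end{prop}
\begin{proof}
The map $f\mapsto f^*$, where $f^*(s):=\overline{f(1-\overline s)}$, is an involution of the field $\cM$. Apply it to matrices entry by entry, and to polynomials through their coefficients. The series in $M_j(\tau)$ have real coefficients, so Proposition \ref{stein} gives
$$
M_j(\tau)^*=\eta\,M_j(\tau)^{-1},\qquad\eta:=(\kappa\kappa^*)^{-1}.
$$
If $P\in J$, then $P^*(\eta Y_1^{-1},\dots,\eta Y_r^{-1})$ therefore also lies in $J$, once it is multiplied by a power of $\prod\det Y_j$. Differentiating it at $\mathbf M$ in a direction $W\in T$, and applying $*$, we find that
\begin{equation}\label{dagger}
W\in T\quad\Longrightarrow\quad W^\dagger:=(M_1W_1^*M_1,\dots,M_rW_r^*M_r)\in T.
\end{equation}

Renumber so that $M_1^{-1},\dots,M_d^{-1}$ is a basis for the $\cM$-span of all the $M_j^{-1}$. Clearly $d\leqslant N$. After clearing determinants, the coordinates of
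$$
Y_1^{-1}\wedge\dots\wedge Y_d^{-1}\wedge Y_j^{-1}
$$
are polynomials with integer coefficients. They vanish at $\mathbf M(\tau_0)$, hence at $\mathbf M$ as formal series, and hence at every $\mathbf M(\tau)$. So they lie in $J$.

Suppose that $W\in T'$ has $W_1=\dots=W_d=0$. The derivative of $Y_j^{-1}$ at $\mathbf M$ in the direction $W^\dagger$ is $-W_j^*$. By \eqref{dagger},
$$
M_1^{-1}\wedge\dots\wedge M_d^{-1}\wedge W_j^*=0 .
$$
Thus $W_j^*$ is a combination of the $M_i^{-1}$, and the definition of $T'$ gives $\Tr(W_j^*W_j)=0$. On the line $\Re s=1/2$ this trace is the sum of the squared absolute values of the entries of the symmetric matrix $W_j$. Hence $W=0$. We conclude that $W\mapsto(W_1,\dots,W_d)$ is injective on $T'$, so that $\dim T'\leqslant dN\leqslant N^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrigid}]
Since $r=N^2+1$, Propositions \ref{lower} and \ref{upper} contradict each other. The path assumed in \S\ref{path} does not exist.
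\end{proof}

\section{Degenerating surfaces}\label{degen}
This section is independent of \S\S\ref{path}--\ref{rigid}. Let $X_m$ be a sequence of type $(g,n)$ that leaves every compact subset of moduli space. By the compactness theorem of Mumford and Bers \cite{Bers}, we may pass to a subsequence with the following property. There are disjoint simple closed geodesics, indexed by a non-empty finite set $\mathcal P$, with lengths $\ell_{e,m}\to0$, whose complements converge smoothly on compact sets to a surface $X_\infty$ of finite area. The limit may be disconnected. It has $n$ old cusps and $2|\mathcal P|$ new ones, and each of its components has a new cusp. Write its scattering matrix in blocks, with the old cusps first:
$$
S(s)=\begin{pmatrix}S_{00}&S_{01}\\S_{10}&S_{11}\end{pmatrix}.
$$

\subsection{Passing through a collar}
The collar about a geodesic of length $\ell$ has metric $d\varrho^2+\ell^2\cosh^2\!\varrho\,d\vartheta^2$, with $\vartheta\in\R/\Z$. Put $x=\sinh\varrho$ and $y=1/(\ell\cosh\varrho)$. On each half of the collar, $y$ converges to the usual coordinate in a new cusp. The constant term in $\vartheta$ of an eigenfunction with eigenvalue $s(1-s)$ satisfies
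$$
\bigl((1+x^2)f'\bigr)'+s(1-s)f=0.
$$
Let $\Re s=1/2$ and $s\neq1/2$. On the two halves we may write
$$
f=a_\pm\,\ell^{-s}f_s(|x|)+b_\pm\,\ell^{s-1}f_{1-s}(|x|),
$$
where $f_s(x)=x^{-s}(1+O(x^{-2}))$ is the Frobenius solution at infinity. As $\ell\to0$, we have $\ell^{-s}f_s\to y^s$ smoothly on compact ranges of $y$, locally uniformly in $s$. The even and odd solutions of the equation are
$$
{}_2F_1\left(\tfrac s2,\tfrac{1-s}2;\tfrac12;-x^2\right),\qquad
x\,{}_2F_1\left(\tfrac{1+s}2,1-\tfrac s2;\tfrac32;-x^2\right).
$$
Their expansions at infinity show that
\begin{equation}\label{collar}
\binom{a_+}{a_-}=\ell^{2s-1}\,\Sigma(s)\binom{b_+}{b_-},\qquad
\Sigma:=\frac12\begin{pmatrix}\mu_++\mu_-&\mu_+-\mu_-\\ \mu_+-\mu_-&\mu_++\mu_-\end{pmatrix},
\end{equation}
where
$$
\mu_+(s)=\frac{\G(\frac12-s)\,\G(\frac s2)^2}{\G(s-\frac12)\,\G(\frac{1-s}2)^2},\qquad
\mu_-(s)=\frac{\G(\frac12-s)\,\G(\frac{1+s}2)^2}{\G(s-\frac12)\,\G(1-\frac s2)^2}.
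$$
Thus $\Sigma$ is meromorphic, and unitary on $\Re s=1/2$. Also $\mu_+(2)=2/(3\pi)$ and $\mu_-(2)=0$, so that
\begin{equation}\label{pos}
\text{every entry of $\Sigma(2)$ is positive.}
\end{equation}

For $z\in\C^{\mathcal P}$ define
\begin{equation}\label{glue}
\Theta:=\bigoplus_{e\in\mathcal P}z_e\Sigma(s),\qquad
\Phi_\infty(s,z):=S_{00}+S_{01}\Theta\,(I-S_{11}\Theta)^{-1}S_{10}.
\end{equation}
Call $s$ \emph{admissible} if $\Re s=1/2$, $s\neq1/2$, and $s(1-s)$ is not an $L^2$-eigenvalue of $X_\infty$. Schulze \cite{Sch} studied the behavior of resolvents and scattering matrices under pinching, away from the continuous spectrum. We need the following statement on the critical line.

\begin{lemma}\label{limit}
Let $s$ be admissible. Suppose that $s_m\to s$ with $\Re s_m=1/2$, that $\ell_{e,m}^{2s_m-1}\to z_e$ for all $e$, and that $I-S_{11}\Theta$ is invertible at $(s,z)$. Then the scattering matrix of $X_m$ at $s_m$ tends to $\Phi_\infty(s,z)$.
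\end{lemma}
\begin{proof}
Fix $a\in\C^n\setminus\{0\}$ and let $u_m=\sum_ia_iE_i(\cdot,s_m)$ on $X_m$. Fix $Y\geqslant1$ with $4\pi^2Y^2>s_m(1-s_m)$ for all $m$. Choose $t_m>0$ so that $v_m=t_mu_m$ has maximum modulus $1$ on the compact set left after removing the parts $y>2Y$ of the cusps and collars.

By elliptic estimates, $v_m$ and its derivatives are bounded on the curves $y=Y$. Hence the coefficients of its constant terms in all cusps and half-collars are bounded. In particular $t_m$ is bounded. Let $v_m^\perp$ be $v_m$ minus its constant term. On $y\geqslant Y$, the function $h=\int|v_m^\perp|^2\,d\vartheta$ satisfies
$$
\operatorname{div}\operatorname{grad}h\geqslant2\bigl(4\pi^2y^2-s_m(1-s_m)\bigr)h\geqslant0,
$$
and it tends to $0$ in the cusps. By the maximum principle it is bounded uniformly in $m$.

Every subsequence therefore has a further subsequence along which $t_m\to t\geqslant0$ and $v_m$ converges smoothly on compact sets to an eigenfunction $v\neq0$ on $X_\infty$, of moderate growth. Let $(ta,a')$ and $(b,b')$ be its coefficients of $y^s$ and $y^{1-s}$ at the old and new cusps. Subtract from $v$ the combination of Eisenstein series with coefficients $(ta,a')$. The result has no $y^s$ terms, so by Green's formula it has no $y^{1-s}$ terms either. It is then square-integrable, and so zero. With \eqref{collar} we obtain
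$$
b=tS_{00}a+S_{01}a',\qquad b'=tS_{10}a+S_{11}a',\qquad a'=\Theta b'.
$$
If $t=0$, then $(I-S_{11}\Theta)b'=0$, so $a'=0$ and $v=0$. Hence $t>0$ and $b/t=\Phi_\infty(s,z)a$, as required.
\end{proof}

\subsection{Compactness}

\begin{proof}[Proof of Theorem \ref{thcompact}]
Suppose that the $X_m$ above are isopolar. By Lemma \ref{nu}, after passing to a subsequence there are $\nu_m>0$ such that
\begin{equation}\label{numphi}
\nu_m^{2s-1}\varphi_{X_m}(s)=\varphi(s)
\end{equation}
is independent of $m$. Let $\mathbf x_m$ be the vector with coordinate $\log\nu_m$ at the index $0$ and coordinates $\log\ell_{e,m}$ at the indices $e\in\mathcal P$.

By a diagonal argument we may assume that $h\cdot\mathbf x_m$ converges in $[-\infty,\infty]$ for every integer vector $h$. Those $h$ with a finite limit form a saturated subgroup $H$. Let $U$ be its orthogonal complement, a rational subspace, and let $\mathbf x_m'$ be the projection of $\mathbf x_m$ to $U$. Then $\mathbf x_m-\mathbf x_m'$ tends to a real vector $\beta$. For large $m$, the coordinates of $-\mathbf x_m'$ indexed by $\mathcal P$ are positive. So $U$ contains an integer vector $l$ with $l_e>0$ for all $e\in\mathcal P$.

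The non-trivial characters of the compact torus $\exp(iU)$ come from integer vectors $h\notin H$, and for these $|h\cdot\mathbf x_m'|\to\infty$. By Weyl's criterion, as $t$ runs over any fixed interval, the curves $\exp(2it\mathbf x_m')$ become equidistributed in this torus. Given an admissible $s$ and $\omega\in\C$ with $|\omega|=1$, we can therefore find $s_m\to s$ on the critical line with
$$
\nu_m^{2s_m-1}\to e^{(2s-1)\beta_0}\omega^{l_0},\qquad
\ell_{e,m}^{2s_m-1}\to z_e:=e^{(2s-1)\beta_e}\omega^{l_e}.
$$
Write $\Xi(s,\omega):=\Phi_\infty(s,z)$ for this $z$. It is a rational function of $\omega$. By Lemma \ref{limit} and \eqref{numphi}, for all but finitely many $\omega$ on the unit circle, $\Xi(s,\omega)$ is unitary and
\begin{equation}\label{mono}
\det\Xi(s,\omega)=\varphi(s)\,e^{(1-2s)\beta_0}\,\omega^{-l_0}.
\end{equation}
This identity then holds for all $\omega$.

For $|\omega|<1$ we have $\|\Theta\|<1$ and $\|S_{11}\|\leqslant1$, so $\Xi$ has no pole in the open disc. By \eqref{mono} it is invertible there when $\omega\neq0$. Unitarity on the circle shows that $\Xi(s,\omega)$ is the inverse of the adjoint of $\Xi(s,1/\overline\omega)$. So there are no poles with $|\omega|>1$, and by boundedness none with $|\omega|=1$. Hence $\Xi(s,\omega)$ is a polynomial in $\omega$ for every admissible $s$.

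On the other hand, \eqref{glue} gives the power series in $\omega$
$$
\Xi(s,\omega)=S_{00}+\sum_{j\geqslant0}S_{01}\Theta\,(S_{11}\Theta)^jS_{10},
$$
whose coefficients are meromorphic functions of $s\in\C$. For some $d$, uncountably many admissible $s$ give a polynomial of degree at most $d$. The coefficients of degree greater than $d$ thus vanish identically in $s$.

Now take $s=2$. By \eqref{Phi}, the entries of $S(2)$ are non-negative, and they are positive for any two cusps, equal or not, on the same component. Choose an old cusp and a new cusp on the same component, and let $e$ be the geodesic giving the latter. By \eqref{pos}, all contributions to the power series are non-negative. The $j$th term contributes a positive multiple of $\omega^{(j+1)l_e}$ to the diagonal entry at the chosen old cusp. For large $j$ this is a contradiction.
\end{proof}

\section{Finiteness}\label{finite}

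\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X_1,X_2,\dots$ are isopolar of type $(g,n)$ and pairwise non-isometric. By Theorem \ref{thcompact}, we may pass to a subsequence and choose markings so that $X_m\to X_*$ in $\cT$. Lemma \ref{nu} gives $\varphi_{X_m}=\pm\nu_m^{1-2s}\varphi_{X_1}$ with $\nu_ma_{X_1}\in\Z$. For large real $s$, \eqref{lip} and dominated convergence show that $\varphi_{X_m}(s)\to\varphi_{X_*}(s)\neq0$. So $\nu_m$ converges, and is eventually constant. Passing to a subsequence again, we may assume that all the $\varphi_{X_m}$ equal one function $\varphi$.

Recall from \S\ref{back} that $\cT$ is open in a real algebraic set. Let $Z$ be a minimal algebraic subset containing infinitely many $X_m$, and discard the other terms of the sequence. Then $Z$ is irreducible of positive dimension. By minimality,
\begin{equation}\label{zar}
\text{a polynomial vanishing at infinitely many $X_m$ vanishes on $Z$.}
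\end{equation}
Expand the determinant of \eqref{Phi} and collect the terms that agree on $Z$:
$$
\kappa(s)^{-n}\varphi_X(s)=\sum_bd_b\,b(X)^{-s}\qquad(X\in Z\cap\cT).
$$
Here $d_b\in\Z$, and $b$ runs over the distinct polynomial functions on $Z$ that arise as products of $n$ factors $c(\alpha)^2$.

Let $d_b\neq0$, and let $B$ be a bound for the numbers $b(X_m)$. By \eqref{lip}, only finitely many of the functions $b'$ take a value at most $B$ at some $X_m$. By \eqref{zar}, for large $m$ none of these, apart from $b$, takes the value $b(X_m)$ at $X_m$. So $b(X_m)^{-s}$ occurs in the fixed series $\kappa^{-n}\varphi$. This leaves finitely many possibilities for $b(X_m)$, and \eqref{zar} shows that $b$ is constant on $Z$. Therefore $\varphi_X=\varphi$ for all $X\in Z\cap\cT$.

The singular locus of $Z$ is a proper algebraic subset \cite[\S3.3]{BCR}, so some $X_m$ is a non-singular point. Near it, $Z\cap\cT$ is a real-analytic manifold of positive dimension. It contains a non-constant real-analytic path, contradicting Theorem \ref{thrigid}.
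\end{proof}

\end{document}
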